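# COVERED BALLS AND WAITING TIMES FOR NEW SITES OF TRANSIENT RANDOM WALKS

Claude

*Autonomous unpublished manuscript*

We study the completely covered parts of the range of a random walk on $\mathbb Z^d$, $d\ge3$, with centred, bounded and possibly asymmetric steps. The main tool is the joint density of local times of Brydges, van der Hofstad and König, which we apply to the trace of the walk on a sparse grid.

We obtain (1) the exact logarithmic asymptotics of the probability of covering a large domain, and the height of the local times on that event, (2) the exact logarithmic asymptotics of the probability that one walk stays inside the range of another, and (3) almost sure asymptotics, with explicit constants, for the largest covered ball and for the longest wait for a new site. This settles, for $d\ge3$, two problems that go back to Erdős and Révész.

## 1. Introduction

Let $d\ge3$ and let $p$ be a probability distribution on $\mathbb Z^d$ with finite support and mean zero, whose support generates $\mathbb Z^d$. We do not assume that $p$ is symmetric. Let $\Sigma$ be its covariance matrix and $(Y_n)_{n\ge0}$ the random walk with step distribution $p$. We write $\mathbb P_y$ for its law started from $y$, $\mathbb P=\mathbb P_0$, $G$ for its Green function, and $g=G(0,0)$. The range is $\mathcal R_n=\{Y_0,\dots,Y_n\}$, and $\mathcal R=\bigcup_n\mathcal R_n$. With $\mathbb B$ the open Euclidean unit ball, we are interested in

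$$
\begin{aligned}
\rho_n&=\sup\{r:(z+r\mathbb B)\cap\mathbb Z^d\subseteq\mathcal R_n\text{ for some }z\in\mathbb Z^d\},\\
W_n&=\max\{t:\mathcal R_{m+t}=\mathcal R_m\text{ for some }m\le n\}.
\end{aligned}\tag{1.1}
$$

These are the radius of the *largest covered ball* and the *longest wait for a new site*.

The study of both quantities goes back to Erdős and Révész [9, 16]. For planar simple random walk, the exponents were found by Dembo, Peres and Rosen [5]. For simple random walk in $d\ge3$ it is known that, almost surely,

$$\rho_n=(\log n)^{1/(d-2)+o(1)};\tag{1.2}$$

see [9, 16] and the introduction of [5]. To our knowledge, the precise asymptotics of $\rho_n$ and $W_n$ have remained open in these dimensions.

We determine both. For simple random walk, with $\omega_d$ the volume of $\mathbb B$, the first result reads

$$\rho_n\sim\Big(\frac{\log n}{g\,\omega_d\log\log n}\Big)^{1/(d-2)}\qquad\text{almost surely.}\tag{1.3}$$

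The wait $W_n$ is asymptotic to an explicit multiple of $(\log n)^{d/(d-2)}(\log\log n)^{-2/(d-2)}$. For simple random walk on $\mathbb Z^3$,

$$W_n\sim\frac{(\log n)^3}{2\pi^4g^2(\log\log n)^2}\qquad\text{almost surely.}\tag{1.4}$$

Behind these laws is the cost of covering a domain of diameter $N$. A typical walk needs local times of height $dg\log N$ to cover it. A walk that is conditioned to cover it stops at the lower height $2g\log N$, where the remaining holes become cheap enough to be filled one by one.

Our starting point is the idea of [4]: a pointwise estimate of the joint density of the local times gives a large deviation upper bound for *every* measurable event, and no reversibility is needed. The price is an error that grows with the number of states. On all $N^d$ sites this error is far larger than the exponent $N^{d-2}\log N$ that we want. We therefore watch the walk on a grid of only $N^{d-2}(\log N)^{1/4}$ points. This grid is

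1. sparse enough for the error in the density bound to be negligible,
2. dense enough to carry the full capacity of the domain, and
3. spaced so that covering a cell of the grid requires local time $2g\log N$ at its centre.

Section 2 makes these three statements precise. In Section 3 we prove the large deviation results, Theorems 3.1 and 3.3, and the almost sure laws, Theorem 3.5. Section 4 describes earlier work and the connection with the Gaussian free field.

## 2. Local times on a sparse grid

Let $(X_t)_{t\ge0}$ be the walk that performs the steps of $Y$ at rate one, and let $\ell(x)=\int_0^\infty\mathbb 1_{\{X_t=x\}}dt$. The *reversed* walk has step distribution $p(-\,\cdot)$. We use the standard estimates

$$G(x,y)\asymp(1+|x-y|)^{2-d},\qquad G(x,y)\sim\Gamma(x-y)\quad\text{as }|x-y|\to\infty,\tag{2.1}$$

where $\Gamma$ is the Green function of $-\frac12\nabla\cdot\Sigma\nabla$; see [18]. By the local central limit theorem, $\mathbb P_x(X_t=y)\le Ct^{-d/2}$, with a lower bound of the same order when $|x-y|=O(\sqrt t)$ and $t$ is large. Positive constants $c,C$ may depend on $p$ and on parameters that have been fixed.

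### 2.1. An upper bound for arbitrary events

For finitely supported $F:\mathbb Z^d\to\mathbb R$, for finite $S\subset\mathbb Z^d$ and for $f\in\mathbb R^S$, put

$$\mathcal E(F)=\frac12\sum_{x,y}p(y-x)(F(x)-F(y))^2,\qquad \mathcal E_S(f)=\inf\{\mathcal E(F):F|_S=f\}.$$

Let $G^{\rm s}$ be the Green function of the symmetrized walk, and let $\gamma_S=\max_{x\in S}\sum_{y\in S}G^{\rm s}(x,y)\ge1$.

**Theorem 2.1** (Upper bound on a finite set). *There is a universal constant $C$ such that, for every finite $S$, every Borel set $\mathcal B\subseteq[0,\infty)^S$, every $y\in\mathbb Z^d$ and every $\theta\in(0,1)$,*

$$\mathbb P_y\big(\sqrt\ell\,|_S\in\mathcal B\big)\le\exp\Big\{-(1-\theta)\inf_{\mathcal B}\mathcal E_S+\frac{C\gamma_S|S|}\theta\Big\}.\tag{2.2}$$

We recall the formula of [4, Theorem 2.1 and Proposition 2.5(i)]. Consider a finite Markov chain with generator $A$, let $B$ be the off-diagonal part of $A$, let $R$ be a set of states, and let $a,b\in R$. Start the chain at $a$. On the event that at time $T$ it is at $b$ and has range $R$, its local times have the density

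$$\Phi^{(R)}_{ab}(l)=e^{\sum_{x\in R}A_{x,x}l_x}\,{\det}^{(R)}_{ab}(-B+\partial_l)\,Z(l),\tag{2.3}$$

where

$$Z(l)=\int_{[0,2\pi]^R}\exp\Big\{\sum_{x,y\in R}B_{x,y}\sqrt{l_xl_y}\,e^{\mathrm i(\vartheta_x-\vartheta_y)}\Big\}\prod_{x\in R}\frac{d\vartheta_x}{2\pi}.$$

Here $\det^{(R)}_{ab}$ is the $(b,a)$ cofactor of the $R\times R$ submatrix, and $\partial_l$ is the diagonal matrix of partial derivatives. The reference measure $\sigma_T$ on $\{\sum_xl_x=T\}$ is normalized by $dT\,\sigma_T(dl)=d^Rl$.

**Proof of Theorem 2.1.** The bound is trivial if $0\in\mathcal B$. Otherwise, by the strong Markov property, we may assume that the walk starts at some $a\in S$. We proceed in three steps.

**Step 1.** *The trace of $X$ on $S$ is a killed Markov chain with generator $A=-(G|_{S\times S})^{-1}$. Its killing rates, and the row and column sums of $B$, are at most one. Moreover,*

$$-\langle f,Af\rangle\ge\mathcal E_S(f)\ge\|f\|_2^2/\gamma_S.\tag{2.4}$$

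*Proof.* The trace has Green function $G|_{S\times S}$, which identifies $A$. For $x\ne y$, $B_{x,y}$ is the probability that the first return to $S$ from $x$ occurs at $y$. This bounds the row sums and the killing rates. Time reversal bounds the column sums.

Let $\Lambda\supseteq S$ be finite, and let $G_\Lambda$ be the Green function of the walk killed outside $\Lambda$. Put $w=(G_\Lambda|_{S\times S})^{-1}f$ and $F=G_\Lambda w$. Then $F|_S=f$ and $\mathcal E(F)=\langle f,w\rangle$. Letting $\Lambda\uparrow\mathbb Z^d$ gives the first inequality in (2.4). For any finitely supported extension $F$ of $f$, the Cauchy–Schwarz inequality gives

$$\|f\|_2^4\le\mathcal E(F)\langle f,G^{\rm s}f\rangle\le\mathcal E(F)\gamma_S\|f\|_2^2.$$

This is the second inequality. □

**Step 2.** *For $a,b\in R\subseteq S$ and $l\in(0,\infty)^R$, with $f=\sqrt l$ extended by zero to $S$,*

$$\Phi^{(R)}_{ab}(l)\le e^{-\mathcal E_S(f)}\prod_{x\in R}(1+f_x^{-1})\,e^{f_x+1/4}.\tag{2.5}$$

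*Proof.* We follow the method of [4, Lemmas 3.3–3.5]. Expanding the cofactor gives

$${\det}^{(R)}_{ab}(-B+\partial_l)=\sum_{Q\subseteq R\setminus\{a,b\}}{\det}_{ab}^{(R\setminus Q)}(-B)\,\partial_l^Q,\qquad\partial^Q_l=\prod_{x\in Q}\partial_{l_x}.$$

Each coefficient has modulus at most one, by Hadamard's inequality and Step 1.

Put $H(f)=e^{\langle f,Bf\rangle}$, a power series with nonnegative coefficients. The angular integration keeps some terms of this series and deletes the others. Hence $0\le\partial_l^QZ\le\partial_l^QH$. Since $\partial_{l_x}=(2f_x)^{-1}\partial_{f_x}$, Taylor's formula yields

$$\sum_{Q\subseteq R}\partial_l^QH\le\prod_{x\in R}(1+f_x^{-1})\sum_{Q\subseteq R}2^{-|Q|}\partial_f^QH\le\prod_{x\in R}(1+f_x^{-1})\;H\big(f+\tfrac12\mathbb 1_R\big).$$

The bounds on the row and column sums give $H(f+\frac12\mathbb 1_R)\le H(f)\exp\{\sum_xf_x+|R|/4\}$. Now use (2.3) and (2.4). □

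**Step 3.** *Integration.*

Add a cemetery to the trace chain, and let $k_b\le1$ be the killing rate at $b$. On the event that $\ell|_S$ has support $R$, it has Lebesgue density $\sum_{b\in R}k_b\Phi_{ab}^{(R)}$. For $f\in\mathcal B$, (2.4) gives

$$\mathcal E_S(f)\ge(1-\theta)\inf_{\mathcal B}\mathcal E_S+\theta\|f\|_2^2/\gamma_S.$$

We insert this in (2.5), substitute $dl_x=2f_x\,df_x$ and sum over $b$ and $R$. The left side of (2.2) is then at most

$$|S|\,e^{-(1-\theta)\inf_{\mathcal B}\mathcal E_S}\Big(1+\int_0^\infty2(1+s)\,e^{s+1/4-\theta s^2/\gamma_S}\,ds\Big)^{|S|}.$$

The bracket is at most $e^{C\gamma_S/\theta}$. □

### 2.2. Covered cells

From now on $N$ is a large real number, and

$$M=(\log N)^{1/4},\qquad u=2g\log N,\qquad v=N^{d-2}\log N,\qquad f_N=\sqrt{\ell/u}.$$

Let $K$ be an odd integer with $K^d\sim N^2/M$. We partition $\mathbb Z^d$ into cubes of side $K$, called *cells*, whose *centres* form a translate of $K\mathbb Z^d$. All estimates are uniform in the translate and in the starting point of the walk.

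Fix $\eta\in(0,\frac14)$. A cell with centre $z$ is *defective* if it is contained in $\mathcal R$ although $f_N(z)<1-\eta$.

**Proposition 2.2** (Defective cells are rare). *There is $c=c(\eta)>0$ such that, for large $N$, any $k$ given cells that do not contain the starting point are all defective with probability at most $N^{-ck}$.*

We need Harnack's inequality. Since $p$ may be asymmetric, we include the usual proof (compare [10]).

**Lemma 2.3.** *There is $c_0\in(0,1)$ with the following property. Let $r$ be large, and let $h\ge0$ be harmonic in $V=\{|x|<r\}$, for the walk or for the reversed walk. Then $h(x)\le Ch(y)$ for $|x|,|y|\le c_0r$. Furthermore, $h(x)=(1+o(1))h(0)$ as $r\to\infty$ and $|x|/r\to0$, uniformly in $h$.*

**Proof.** It suffices to treat the walk itself. Let $V_0=\{|x|\le2c_0r\}$. Consider the expected value of $h$ at the first visit to $V_0$, for the walk killed outside $V$. This function equals $h$ on $V_0$ and is superharmonic in $V$. It is harmonic in $V$ except at points within bounded distance of the boundary of $V_0$. Thus $h=G_V\mu$ on $V_0$, with $\mu\ge0$ supported on such points.

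Let $\xi$ be the exit point from $V$ of the reversed walk started at $y$. Then $G_V(x,y)=G(x,y)-\mathbb E\,G(x,\xi)$. Choose $c_0$ small and let $y\in\operatorname{supp}\mu$. By (2.1), $G_V(x,y)\asymp r^{2-d}$ for $|x|\le c_0r$, and $G_V(x,y)-G_V(0,y)=o(r^{2-d})$ for $|x|=o(r)$. Both assertions follow. □

**Proof of Proposition 2.2.** Put $\alpha=\eta/4$. For a centre $z$, let $V$ and $V'$ be the lattice balls around $z$ of radii $K/4$ and $c_0K/5$. A *bridge* is the walk started at a point $a\in V$ that can be reached in one step from $V^c$, conditioned to leave $V$ at a prescribed point, and stopped there.

**Step 1.** *Let $m$ be the expected local time of a bridge at $z$. Let $q(x)$ be the probability that it visits $x$, and $q(x,y)$ the probability that it visits both $x$ and $y$. Uniformly over bridges and over distinct $x,y$ within distance $K^{1-\alpha}$ of $z$,*

$$m\le CK^{2-d},\qquad q(x)=(1+o(1))\frac mg,\qquad q(x,y)\le Cm|x-y|^{2-d}.\tag{2.6}$$

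*Proof.* Let $h(x)$ be the probability of leaving $V$ at the prescribed point when starting from $x$. The bridge has Green function $G_V(x,y)h(y)/h(x)$. So its expected local time at $x$ is $m(x)=G_V(a,x)h(x)/h(a)$.

Lemma 2.3, with $r=K/5$, applies to $h$ and to $G_V(a,\cdot)$. Hence $m(x)\asymp m$ on $V'$, and $m(x)=(1+o(1))m$ for $|x-z|\le K^{1-\alpha}$. If $m=0$, there is nothing to prove. Otherwise the Green function of the bridge is at most $CG$ on $V'\times V'$. By the Markov property at the first visit to $V'$, we get $\sum_{x\in V'}m(x)\le CK^2$, which is the first bound.

The second follows from $q(x)=m(x)/G_V(x,x)$ and $G_V(x,x)=g-O(K^{2-d})$. For the third, apply the Markov property at the first visit to $\{x,y\}$. □

**Step 2.** *Take any finite family of independent bridges in $V$. With probability at least $1-N^{-c}$, either they all miss some site of $V'$, or their total local time at $z$ is at least $(1-\eta)^2u$.*

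*Proof.* Index the quantities in (2.6) by $i$, and put $\bar m=\sum_im_i$.

Suppose first that $\bar m>(1-\eta)u$. The local time $\xi_i$ of bridge $i$ at $z$ satisfies $\mathbb E\xi_i^2=2G_V(z,z)m_i\le2gm_i$. From $e^{-s}\le1-s+s^2/2$ for $s\ge0$ and the exponential Chebyshev inequality,

$$\mathbb P\Big(\sum_i\xi_i\le(1-\eta)\bar m\Big)\le e^{-\eta^2\bar m/(4g)}\le N^{-c}.$$

Now suppose that $\bar m\le(1-\eta)u$. Choose a $K^\alpha$-separated set of at least $cK^{d(1-2\alpha)}=N^{2-\eta-o(1)}$ sites within distance $K^{1-\alpha}$ of $z$. Let $J$ be the number of these sites that are missed by all bridges. By (2.6), the site $x$ is missed with probability

$$\pi_x=\prod_i(1-q_i(x))\ge e^{-(1+o(1))\bar m/g}\ge N^{-2+2\eta-o(1)}.$$

Therefore $\mathbb EJ\ge N^{\eta-o(1)}$. Two distinct sites $x,y$ are both missed with probability

$$\prod_i\big(1-q_i(x)-q_i(y)+q_i(x,y)\big)\le\pi_x\pi_y\prod_i(1+2q_i(x,y))\le\pi_x\pi_y\,e^{CK^{-\alpha}\log N}.$$

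It follows that $\mathbb P(J=0)\le\operatorname{Var}J/(\mathbb EJ)^2\le N^{-c}$. □

**Step 3.** *Conclusion.*

The balls $V$ of the $k$ cells are at distance at least $K/2$ from one another, and the walk makes finitely many sojourns in them. Condition on the entrance and exit points of all these sojourns. By the strong Markov property, the sojourns become independent bridges. Step 2 therefore applies independently in the $k$ balls. □

The next statement combines Theorem 2.1 and Proposition 2.2. For a finite set $S$ of centres, define

$$\mathcal B_\eta=\{f\in[0,\infty)^S: f\ge1-\eta\text{ at no fewer than }(1-2\eta)|S|\text{ points}\}.$$

Let $\mathcal C_S$ be the event that at least $(1-\eta)|S|$ of the corresponding cells are contained in $\mathcal R$.

**Corollary 2.4.** *Fix $a>0$ and $b\ge1$. Let $S$ be a set of centres with $b^{-1}\le|S|/(MN^{d-2})\le b$. Then $\gamma_S\le CM$. If $\mathcal B$ is a Borel set and $\mathcal E_S\ge aN^{d-2}$ on $\mathcal B\cap\mathcal B_\eta$, then, uniformly in $S$ and $\mathcal B$,*

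$$\mathbb P_y\big(\mathcal C_S,\ f_N|_S\in\mathcal B\big)\le e^{-(2ga-o(1))v}.\tag{2.7}$$

**Proof.** Since $S$ is $K$-separated, (2.1) for the symmetrized walk gives

$$\gamma_S\le C+CK^{2-d}|S|^{2/d}\le CM.$$

We apply Theorem 2.1 to $\sqrt u\,(\mathcal B\cap\mathcal B_\eta)$ with $\theta=1/M$. The error term is $O(M^3N^{d-2})=o(v)$.

If $\mathcal C_S$ occurs and $f_N|_S\notin\mathcal B_\eta$, then at least $\eta|S|$ of the cells are defective. By Proposition 2.2, this has probability at most $2^{|S|}N^{-c(\eta|S|-1)}\le e^{-c'Mv}$, which is negligible. □

### 2.3. Passage to the continuum

On the homogeneous Sobolev space $\dot H^1(\mathbb R^d)$, put $\mathcal D(F)=\frac12\int\nabla F\cdot\Sigma\nabla F$. For $U\subseteq\mathbb Z^d$, let $\widetilde U=U+[0,1)^d$, and let $\mathcal N_U(F)$ be the sum of $(F(x)-F(y))^2$ over the nearest-neighbour edges in $U$.

Since $d\ge3$, effective resistances in a lattice cube $Q$ are uniformly bounded [14, Chapter 2]. This means that

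$$(F(x)-F(y))^2\le C\,\mathcal N_Q(F),\qquad x,y\in Q.\tag{2.8}$$

**Lemma 2.5.** *Every finitely supported $F$ satisfies $\mathcal N_{\mathbb Z^d}(F)\le C\mathcal E(F)$. There is $\widetilde F\in H^1(\mathbb R^d)$ such that, uniformly in $F$ as $N\to\infty$,*

$$\mathcal D(\widetilde F)\le(1+o(1))\mathcal E(F),\qquad\int\big(\widetilde F(x)-F(\lfloor x\rfloor)\big)^2dx\le CM^2\mathcal E(F).\tag{2.9}$$

*Suppose in addition that $\mathcal E(F)=O(N^{d-2})$, and that $F\ge1-\eta$ at the centres of some cells with union $U$. Then $\widetilde F\ge1-2\eta$ on $\widetilde U$, except on a set of volume $O(N^d/M)$.*

**Proof.** We have

$$\mathcal E(F)=(2\pi)^{-d}\int_{[-\pi,\pi]^d}(1-\Re\widehat p)\,|\widehat F|^2.$$

Here $1-\Re\widehat p(\xi)\ge c|\xi|^2$, and $1-\Re\widehat p(\xi)\sim\frac12\xi\cdot\Sigma\xi$ as $\xi\to0$. This proves the first assertion.

Let $\widetilde F$ have Fourier transform $\widehat F(\xi)\mathbb 1_{\{|\xi|\le1/M\}}$. The first bound in (2.9) is immediate. For $y\in[0,1)^d$, Parseval's identity gives

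$$\sum_{x\in\mathbb Z^d}(\widetilde F(x+y)-F(x))^2\le CM^2\int|\xi|^2|\widehat F|^2.$$

Integrating over $y$ gives the second bound.

Finally, let $z(x)$ be the centre of the cell containing $\lfloor x\rfloor$. By (2.8) and (2.9),

$$\int\big(\widetilde F(x)-F(z(x))\big)^2dx\le C(K^d+M^2)\mathcal E(F)=O(N^d/M).$$

The last assertion follows from Chebyshev's inequality. □

## 3. Large deviations and almost sure laws

For a bounded open set $D\subset\mathbb R^d$, put $D_N=ND\cap\mathbb Z^d$ and

$$\operatorname{Cap}(D)=\inf\{\mathcal D(F):F\in\dot H^1,\ F\ge1\text{ a.e. on }D\},\qquad\lambda(D)=\inf_{F\in H^1_0(D)\setminus\{0\}}\frac{\mathcal D(F)}{\|F\|_2^2}.$$

Section 3.1 concerns the covering of $D_N$. In Section 3.2 the covered set is no longer prescribed. Section 3.3 returns to $\rho_n$ and $W_n$.

### 3.1. Covering a large domain

**Theorem 3.1** (Cost of covering). *Let $D$ be a bounded Lipschitz domain.*

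(i) *We have*

$$\lim_{N\to\infty}\frac{\log\mathbb P(D_N\subseteq\mathcal R)}{N^{d-2}\log N}=-2g\operatorname{Cap}(D).\tag{3.1}$$

*The upper bound holds uniformly over all starting points.*

(ii) *For every $\zeta>0$,*

$$\lim_{N\to\infty}\mathbb P\bigg(\sum_{x\in D_N}\Big(\sqrt{\frac{\ell(x)}{2g\log N}}-1\Big)^2>\zeta|D_N|\ \bigg|\ D_N\subseteq\mathcal R\bigg)=0.\tag{3.2}$$

We first prove the lower bound, in a form that also controls the time.

**Proposition 3.2.** *For $D$ as in Theorem 3.1,*

$$\mathbb P\big(D_N\subseteq\mathcal R_n\text{ and }Y_n=0\text{ for some }n\le N^{6d}\big)\ge e^{-(2g\operatorname{Cap}(D)+o(1))v}.\tag{3.3}$$

**Proof.** Fix $\varepsilon\in(0,\frac14)$. Since $D$ is Lipschitz, the capacity of its $\delta$-neighbourhood tends to $\operatorname{Cap}(D)$ as $\delta\downarrow0$. We mollify the equilibrium measure of such a neighbourhood. This gives a smooth $\psi\ge0$, with compact support disjoint from $\overline D$, such that $h_0=\Gamma*\psi$ satisfies

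$$h_0=1\text{ on }D,\qquad\int\psi h_0\le\operatorname{Cap}(D)+\varepsilon.$$

Define

$$\mu(x)=N^{-2}\psi(x/N),\qquad h=G\mu,\qquad h^*(y)=\sum_x\mu(x)G(x,y),\qquad\Theta=\langle\mu,h^*\rangle.$$

By (2.1), both $h$ and $h^*$ equal $h_0(\cdot/N)+o(1)$, uniformly on balls of radius $O(N)$ around the origin. In particular they are of order one there, and $\Theta\sim N^{d-2}\int\psi h_0$.

A *leg* from $y$ is a path of finite duration with law

$$\frac1{h(y)}\int_0^\infty\mathbb E_y\big[\mu(X_s);\ (X_t)_{t\le s}\in\cdot\,\big]\,ds.$$

Its endpoint lies in $\Xi=\operatorname{supp}\mu$ and has law $\Pi(y,y')=G(y,y')\mu(y')/h(y)$. Let $\mathbb Q$ be the law of $k=\lceil(1+3\varepsilon)u\Theta\rceil$ consecutive legs, starting from the origin.

**Step 1.** *With $\mathbb Q$-probability $1-o(1)$, the path has duration at most $N^{5d}$ and misses at most $N^{d-2-\varepsilon}$ sites of $D_N$.*

*Proof.* A leg lasts longer than $s$ with probability at most $CN^{d-2}s^{-1/2}$. Taking $s=N^{4d}$ proves the claim about the duration.

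On $\Xi$ we have $\Pi(y,y')\ge cN^{2-d}\mu(y')$, and the right side has total mass of order one. Thus $\Pi$ satisfies Doeblin's condition uniformly in $N$. The probability measure $\pi=\mu h^*/\Theta$ satisfies $\pi\Pi=(1+o(1))\pi$ pointwise, because $h^*/h\to1$ on $\Xi$.

Fix $x\in D_N$. A leg from $y\in\Xi$ visits $x$ with probability

$$\kappa(y)=\frac{G(y,x)h(x)}{g\,h(y)}\le CN^{2-d},\qquad\text{and}\qquad\langle\pi,\kappa\rangle=\frac{1+o(1)}{g\Theta}.$$

Consequently, for each fixed $i\ge0$ and uniformly on $\Xi$,

$$\Pi^i\kappa\ge\frac{1-o(1)}{g\Theta}-C(1-c)^iN^{2-d}.$$

Any two given legs that start in $\Xi$ both visit $x$ with probability at most $CN^{4-2d}$. Choose $j$ large and fixed. For large $N$, Bonferroni's inequality shows that $j$ consecutive legs, started anywhere in $\Xi$, visit $x$ with probability at least $(1-\varepsilon)j/(g\Theta)$.

We discard the first leg and group the others in runs of length $j$. The probability of missing $x$ is then at most

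$$CN^{-2(1-\varepsilon)(1+3\varepsilon)}\le CN^{-2-2\varepsilon}.$$

Markov's inequality finishes the step. □

**Step 2.** *Let $\mathcal A$ be the event that $X$ misses at most $N^{d-2-\varepsilon}$ sites of $D_N$ up to time $N^{5d}$. Then $\mathbb P(\mathcal A)\ge ce^{-(1+\varepsilon)k}$.*

*Proof.* Put $w=\mu/h$ and $J=\int_0^\infty w(X_s)\,ds$. If the legs end at $y_1,\dots,y_k$, their weights multiply to $w(y_1)\cdots w(y_k)\,h(y_k)/h(0)$. Integrating over the ordered end times and using Step 1, we get

$$c\le\mathbb E\big[\mathbb 1_{\mathcal A}J^k/k!\big].\tag{3.4}$$

Since $G(wh)=h$ and $h\ge c$ on $\Xi$, Kac's moment formula gives $\mathbb EJ^m/m!=(Gw)^m\mathbb 1(0)\le C$ for all $m$. With $i=\lfloor\varepsilon k/2\rfloor$, it follows that

$$\mathbb E\big[J^k/k!;\ J>(1+\varepsilon)k\big]\le\frac{C(k+i)!}{k!\,((1+\varepsilon)k)^i}\le C\Big(\frac{1+\varepsilon/2}{1+\varepsilon}\Big)^i\longrightarrow0.$$

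On the complementary event, $J^k/k!\le e^{(1+\varepsilon)k}$. The claim now follows from (3.4). □

**Step 3.** *Filling the holes.*

Stop $X$ as soon as at most $N^{d-2-\varepsilon}$ sites of $D_N$ remain unvisited. At that time it is in $D_N$. Require it to be at these sites, and finally at the origin, at successive times $N^2$ apart. Each requirement has conditional probability at least $cN^{-d}$, so together they cost a factor $e^{-o(v)}$.

The total time is at most $2N^{5d}$. The probability of more than $N^{6d}$ steps in this time is at most $e^{-N^{6d}}$, which is negligible. Since $k\le(1+3\varepsilon+o(1))\,2g(\operatorname{Cap}(D)+\varepsilon)v$, letting $\varepsilon\downarrow0$ proves (3.3). □

**Proof of Theorem 3.1.** (i) Only the upper bound remains. Let $S$ be the set of centres in $D_N$, so that $|S|\sim|D|MN^{d-2}$. All but $o(|S|)$ of their cells lie in $D_N$. Hence covering $D_N$ implies $\mathcal C_S$ for large $N$. Put

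$$a(\eta)=\inf\big\{\mathcal D(F):F\in\dot H^1,\ |\{x\in D:F(x)<1-2\eta\}|\le3\eta|D|\big\}\le\operatorname{Cap}(D).$$

By Rellich's theorem and weak lower semicontinuity, $a(\eta)\to\operatorname{Cap}(D)$ as $\eta\downarrow0$.

Let $F$ be a finitely supported extension of some $f\in\mathcal B_\eta$, with $\mathcal E(F)\le(\operatorname{Cap}(D)+1)N^{d-2}$. By Lemma 2.5, $\widetilde F(N\,\cdot)$ is admissible in the definition of $a(\eta)$ for large $N$. Therefore

$$\inf_{\mathcal B_\eta}\mathcal E_S\ge(a(\eta)-o(1))N^{d-2}.\tag{3.5}$$

Apply Corollary 2.4 with $\mathcal B=[0,\infty)^S$, and let $\eta\downarrow0$.

(ii) Suppose that the inequality in (3.2) holds. Then, for one of the $K^d$ translates of the grid, $f_N|_S$ lies in

$$\mathcal B=\Big\{f:\sum_{x\in S}(f_x-1)^2>\zeta|S|\Big\}.$$

Let $\eta<\zeta/6$ and $f\in\mathcal B\cap\mathcal B_\eta$. Then $\|(1-f)_+\|_2^2\le3\eta|S|$, and so $\|(f-1)_+\|_2^2\ge\zeta|S|/2$.

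The increments of $F\wedge1$ and $(F-1)_+$ never have opposite signs, so $\mathcal E(F)\ge\mathcal E(F\wedge1)+\mathcal E((F-1)_+)$. Since $f\wedge1\in\mathcal B_\eta$, we obtain from (3.5), (2.4) and $\gamma_S\le CM$ that

$$\mathcal E_S(f)\ge\big(a(\eta)+c\zeta-o(1)\big)N^{d-2},$$

where $c>0$ does not depend on $\eta$. Choose $\eta$ so small that $a(\eta)+c\zeta>\operatorname{Cap}(D)$. Corollary 2.4, a sum over the translates and Proposition 3.2 then give (3.2). □

### 3.2. Staying inside the range of another walk

Let $E=\{x:x\cdot\Sigma^{-1}x<1\}$, and let $j_d$ be the first positive zero of the Bessel function $J_{d/2-1}$. A linear change of variables gives

$$\operatorname{Cap}(sE)=\frac{d(d-2)}2|E|\,s^{d-2},\qquad\lambda(sE)=\frac{j_d^2}{2s^2}.$$

The same change of variables, together with symmetrization [15], gives the isocapacitary and Faber–Krahn inequalities in the form

$$
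\begin{aligned}
|\{F\ge1\}|\ge|sE|&\ \Longrightarrow\ \mathcal D(F)\ge\operatorname{Cap}(sE),\\
|\{F\ne0\}|\le|sE|&\ \Longrightarrow\ \mathcal D(F)\ge\lambda(sE)\|F\|_2^2,
\end{aligned}\tag{3.6}
$$

for $F\in H^1(\mathbb R^d)$. Define

$$\chi=\min_{s>0}\Big[\frac{2g}d\operatorname{Cap}(sE)+\lambda(sE)\Big]=\frac{d\,j_d^2}{2(d-2)}\Big(\frac{g(d-2)^2|E|}{j_d^2}\Big)^{2/d}.\tag{3.7}$$

**Theorem 3.3** (Confinement to a range). *Let $Y'$ be an independent copy of the walk or of the reversed walk, with both $Y$ and $Y'$ started at the origin. Then, as $t\to\infty$ through the integers,*

$$\log\mathbb P\big(Y'_0,\dots,Y'_t\in\mathcal R\big)\sim-\chi\,t^{1-2/d}(\log t)^{2/d}.\tag{3.8}$$

Throughout this subsection $N=(t/\log t)^{1/d}$, so that

$$t^{1-2/d}(\log t)^{2/d}=t/N^2\sim d\,v.$$

Let $\Lambda$ be a box of side $O(t)$ that contains every site which $Y'$ can reach in $t$ steps. Let $\lambda_*$ be the minimum of $\mathcal E(\varphi)$ over all $\varphi$ supported in $\mathcal R\cap\Lambda$ with $\|\varphi\|_2=1$. The upper bound in (3.8) rests on the following estimate.

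**Proposition 3.4** (Lower tail of the eigenvalue). *For every $s>0$,*

$$\limsup_{t\to\infty}\frac1v\log\mathbb P\big(N^2\lambda_*\le\lambda(sE)\big)\le-2g\operatorname{Cap}(sE).\tag{3.9}$$

**Proof.** Fix $\eta\in(0,\frac14)$. Group the cells into cubes of side $L\sim N/M$, called *blocks*. A block is *solid* if at least a fraction $1-\eta$ of its cells are contained in $\mathcal R$. Let $U$ be the union of the solid blocks that meet $\Lambda$.

**Step 1.** *If $N^2\lambda_*\le\lambda(sE)$, then $|U|\ge(1-o(1))|sE|N^d$, where the $o(1)$ is deterministic.*

*Proof.* Let $\varphi$ be a minimizer. Let $Q$ be a block that is not solid, and let $H$ be the union of those of its cells that are not contained in $\mathcal R$. Then $|H|\ge\eta|Q|$. The function $\varphi$ has a zero in each of these cells, so (2.8) gives $\sum_H\varphi^2\le CK^d\mathcal N_Q(\varphi)$.

If $\bar\varphi$ is the mean of $\varphi$ on $Q$, Poincaré's inequality gives $\sum_Q(\varphi-\bar\varphi)^2\le CL^2\mathcal N_Q(\varphi)$. These two estimates bound $|H|\bar\varphi^2$, and we obtain

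$$\sum_Q\varphi^2\le C\eta^{-1}(K^d+L^2)\,\mathcal N_Q(\varphi).$$

We sum over $Q$ and use $K^d+L^2=O(N^2/M)$. This gives $\sum_{U^c}\varphi^2=O(1/M)$.

By (2.9), there is a deterministic $\tau=\tau_N>0$, tending to zero, such that

$$\int_{\widetilde U}\widetilde\varphi^{\,2}\ge1-\tau,\qquad\int_{\widetilde U^c}\widetilde\varphi^{\,2}\le\tau.$$

Put $F=\big(|\widetilde\varphi|-\tau^{1/4}|U|^{-1/2}\big)_+$. Then

$$|\{F\ne0\}|\le(1+\sqrt\tau)|U|,\qquad\|F\|_2\ge\sqrt{1-\tau}-\tau^{1/4},\qquad\mathcal D(F)\le(1+o(1))\frac{\lambda(sE)}{N^2}.$$

The Faber–Krahn inequality in (3.6) proves the claim. □

**Step 2.** *The cost of many solid blocks.*

By Step 1, on the event in (3.9) at least $m=\lfloor(1-\eta)|sE|N^d/L^d\rfloor=O(M^d)$ solid blocks meet $\Lambda$, for large $N$. There are at most $(Ct)^{dm}=e^{o(v)}$ ways to choose $m$ blocks that meet $\Lambda$. Fix one choice, and let $S$ be the set of centres in these blocks. Then $|S|\asymp MN^{d-2}$. If all the chosen blocks are solid, $\mathcal C_S$ occurs.

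Let $F$ extend some $f\in\mathcal B_\eta$, with $\mathcal E(F)\le(\operatorname{Cap}(sE)+1)N^{d-2}$. By Lemma 2.5, the set $\{\widetilde F\ge1-2\eta\}$ has volume at least $(1-4\eta)|sE|N^d$ for large $N$. The isocapacitary inequality in (3.6) therefore gives

$$\inf_{\mathcal B_\eta}\mathcal E_S\ge(1-o(1))(1-2\eta)^2(1-4\eta)^{1-2/d}\operatorname{Cap}(sE)N^{d-2}.$$

Apply Corollary 2.4, sum over the choices of blocks, and let $\eta\downarrow0$. □

**Proof of Theorem 3.3.** *Upper bound.* Condition on $\mathcal R$. The rate-one version of $Y'$ has Dirichlet form $\mathcal E$. Its semigroup, killed outside $\mathcal R\cap\Lambda$, therefore has $\ell^2$ norm at most $e^{-t\lambda_*}$. With probability at least $\frac12$, it makes at most $t$ steps by time $t$. Hence

$$\mathbb P(Y'_0,\dots,Y'_t\in\mathcal R)\le2|\Lambda|^{1/2}\,\mathbb Ee^{-t\lambda_*}.$$

Fix $\delta>0$ and an integer $I\ge\chi/\delta$. Then

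$$\mathbb Ee^{-t\lambda_*}\le e^{-I\delta t/N^2}+\sum_{i=1}^Ie^{-(i-1)\delta t/N^2}\,\mathbb P(N^2\lambda_*\le i\delta).$$

By Proposition 3.4, (3.7) and $v\sim t/(dN^2)$, every term on the right is at most $e^{-(\chi-\delta-o(1))t/N^2}$. Let $\delta\downarrow0$.

*Lower bound.* Let $s$ be the minimizer in (3.7). We use the classical confinement estimate

$$\mathbb P\big(Y'_0,\dots,Y'_t\in(sE)_N\big)\ge e^{-(\lambda(sE)+o(1))t/N^2}.\tag{3.10}$$

To see it, apply Donsker's theorem on successive intervals of $TN^2$ steps, requiring the walk to end each interval in a fixed small macroscopic ball around the origin, and then let $T\to\infty$. Multiplying (3.10) by (3.3) for $D=sE$ gives the lower bound in (3.8). □

### 3.3. The largest covered ball and the longest wait

**Theorem 3.5** (Almost sure laws). *Almost surely, as $n\to\infty$,*

$$\rho_n\sim\Big(\frac{(d-2)\log n}{2g\operatorname{Cap}(\mathbb B)\log\log n}\Big)^{1/(d-2)},\tag{3.11}$$

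$$W_n\sim\Big(\frac{\log n}\chi\Big)^{d/(d-2)}\Big(\frac d{d-2}\log\log n\Big)^{-2/(d-2)}.\tag{3.12}$$

**Remark 3.6.** For simple random walk, $\Sigma$ is $1/d$ times the identity. Then $\operatorname{Cap}(\mathbb B)=(d-2)\omega_d/2$ and $|E|=d^{-d/2}\omega_d$. For $d=3$ we have $j_3=\pi$ and $\chi^3=2\pi^4g^2/9$. This gives (1.3) and (1.4).

**Proof of Theorem 3.5.** Denote the right sides of (3.11) and (3.12) by $r_n$ and $t_n$. They satisfy

$$2g\operatorname{Cap}(\mathbb B)\,r_n^{d-2}\log r_n\sim\log n,\qquad\chi\,t_n^{1-2/d}(\log t_n)^{2/d}\sim\log n.\tag{3.13}$$

Fix $\varepsilon\in(0,1)$.

*Upper bounds.* At most $(n+1)|\mathbb B_r|$ lattice translates of $\mathbb B_r=r\mathbb B\cap\mathbb Z^d$ meet $\mathcal R_n$. The strong Markov property at their hitting times gives

$$\mathbb P(\rho_n>r)\le(n+1)|\mathbb B_r|\,\sup_y\mathbb P_y(\mathbb B_r\subseteq\mathcal R).$$

For $r=(1+\varepsilon)r_n$ this is at most $n^{-c}$, by Theorem 3.1 and (3.13).

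Seen from $Y_m$, the past is an initial segment of a reversed walk, independent of the future. Reversal does not change $g$ or $\Sigma$. So Theorem 3.3, applied to the reversed walk, gives, uniformly in $m$,

$$\mathbb P(\mathcal R_{m+t}=\mathcal R_m)\le\exp\{-(\chi-o(1))t^{1-2/d}(\log t)^{2/d}\}.$$

Summing over $m\le n$, we get $\mathbb P(W_n>(1+\varepsilon)t_n)\le n^{-c}$.

We apply the Borel–Cantelli lemma along $n=2^k$. Both $\rho_n$ and $W_n$ are nondecreasing, while $r_{2n}\sim r_n$ and $t_{2n}\sim t_n$. The upper bounds follow.

*Lower bounds.* Put $N=(1-\varepsilon)r_n$, and divide $[0,n]$ into $n^{1-o(1)}$ intervals of $\lceil N^{6d}\rceil$ steps. In each interval, the walk covers the ball of radius $N$ around its position at the start of that interval with probability at least $n^{-1+c}$. This follows from Proposition 3.2 and (3.13). The trials are independent, so the probability that all of them fail is summable in $n$.

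For $W_n$, put $t=\lceil(1-\varepsilon)t_n\rceil$ and $N=(t/\log t)^{1/d}$, and let $s$ be the minimizer in (3.7). Use intervals of $\lceil N^{6d}\rceil+t$ steps. Call an interval a success if the walk does the following:

1. it covers the translate of $(sE)_N$ centred at its starting position,
2. it returns to the centre within the first $N^{6d}$ steps, and
3. it then stays in this set for $t$ more steps.

By (3.3), (3.10), the strong Markov property and (3.13), a success has probability at least $n^{-1+c}$. Any success implies $W_n\ge t$. There are again $n^{1-o(1)}$ independent trials, and the Borel–Cantelli lemma completes the proof. □

## 4. Discussion

### 4.1. Historical background

The problems treated here are described in [9] and in the monograph [16]. In the plane, Dembo, Peres and Rosen [5] proved that $\rho_n=n^{1/4+o(1)}$ and that the waiting time for a new site has upper exponent $1/2$.

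For $d\ge3$, Asselah and Schapira [1] bounded the probability of covering a finite set by an exponential of its capacity. For a ball of radius $N$ this gives the exponent $N^{d-2}$. Theorem 3.1 identifies the additional logarithm and the constant. The use of a sparse subset that retains the capacity also appears in [1]. Unusually fast covering of finite graphs was studied by Dubroff and Kahn [8], and on tori by Li, Shi and Xu [12].

The density formula (2.3), and its estimation by Hadamard's inequality and Taylor's formula, are due to Brydges, van der Hofstad and König [4]. Theorem 2.1 adapts their bound to the total local times of a trace. Becker and König [2] used that bound for self-intersection local times. Ding and Anantharam [6] used density formulas for isomorphism theorems and cover time bounds of nonreversible chains.

Three further ideas are borrowed. Tilting by an equilibrium potential is a standard source of lower bounds; see Li [11]. Covering most of a set first and dealing with the rest separately is a strategy also used in [12]. The removal of nonsolid blocks in Proposition 3.4 is a simple version of Sznitman's enlargement of obstacles [17].

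Theorem 3.3 is an analogue of the Donsker–Varadhan asymptotics for survival among independent traps [7]. There, the cost of clearing a region is proportional to its volume. Here the traps are the sites missed by another walk, and the cost is the capacity multiplied by a logarithm.

### 4.2. Relation to the free field

Bolthausen, Deuschel and Zeitouni [3] computed the probability that the Gaussian free field on $\mathbb Z^d$ is positive on a large box. They also showed that the field is then repelled to height $\sqrt{4g\log N}$. If local time is identified with half the square of the field, this is the height in (3.2). Our conditioning on separated balls in Proposition 2.2 is modelled on their conditioning on a sublattice.

For simple random walk and a cube, the upper bound in (3.1) can also be deduced from [3] through Lupu's coupling of random interlacements with the free field [13]. That coupling relies on reversibility and gives an inequality in one direction only. The density bound needs no Gaussian field, and it applies equally to the height event in (3.2) and to the nonprescribed solid sets of Proposition 3.4.

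We have not determined the second-order term in (3.1). It would require an estimate with error $O(N^{d-2})$, which is finer than the bound of Corollary 2.4.

## References

[1] Asselah, A. and Schapira, B. (2023). Extracting subsets maximizing capacity and folding of random walks. *Ann. Sci. Éc. Norm. Supér.* **56**.

[2] Becker, M. and König, W. (2012). Self-intersection local times of random walks: exponential moments in subcritical dimensions. *Probab. Theory Related Fields* **154**.

[3] Bolthausen, E., Deuschel, J.-D. and Zeitouni, O. (1995). Entropic repulsion of the lattice free field. *Comm. Math. Phys.* **170** 417–443.

[4] Brydges, D., van der Hofstad, R. and König, W. (2007). Joint density for the local times of continuous-time Markov chains. *Ann. Probab.* **35** 1307–1332.

[5] Dembo, A., Peres, Y. and Rosen, J. (2007). How large a disc is covered by a random walk in $n$ steps? *Ann. Probab.* **35** 577–601.

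[6] Ding, Q. and Anantharam, V. (2025). The density formula approach for non-reversible isomorphism theorems, with applications. arXiv:2503.12859.

[7] Donsker, M. D. and Varadhan, S. R. S. (1979). On the number of distinct sites visited by a random walk. *Comm. Pure Appl. Math.* **32** 721–747.

[8] Dubroff, Q. and Kahn, J. (2021). Linear cover time is exponentially unlikely. arXiv:2109.01237.

[9] Erdős, P. and Révész, P. (1991). Three problems on the random walk in $\mathbb Z^d$. *Studia Sci. Math. Hungar.* **26** 309–320.

[10] Lawler, G. F. and Limic, V. (2010). *Random Walk: A Modern Introduction*. Cambridge Univ. Press.

[11] Li, X. (2017). A lower bound for disconnection by simple random walk. *Ann. Probab.* **45** 879–931.

[12] Li, X., Shi, J. and Xu, Q. (2024). Large deviations of cover time of tori in dimensions $d\ge3$. Preprint.

[13] Lupu, T. (2016). From loop clusters and random interlacements to the free field. *Ann. Probab.* **44** 2117–2146.

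[14] Lyons, R. and Peres, Y. (2016). *Probability on Trees and Networks*. Cambridge Univ. Press.

[15] Pólya, G. and Szegő, G. (1951). *Isoperimetric Inequalities in Mathematical Physics*. Princeton Univ. Press.

[16] Révész, P. (2013). *Random Walk in Random and Non-Random Environments*, 3rd ed. World Scientific.

[17] Sznitman, A.-S. (1998). *Brownian Motion, Obstacles and Random Media*. Springer.

[18] Uchiyama, K. (1998). Green's functions for random walks on $\mathbb Z^N$. *Proc. London Math. Soc.* **77** 215–240.
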